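\documentclass[12pt]{article}
\usepackage{amsmath}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\HH{\mathbf{H}}
\def\PP{\mathbf{P}}
\def\x{\mathbf{x}}
\def\va{\mathbf{a}}
\def\vb{\mathbf{b}}
\def\vd{\mathbf{d}}
\def\ve{\mathbf{e}}
\def\Im{\mathrm{Im}\,}
\def\Re{\mathrm{Re}\,}
\def\dist{\mathrm{dist}}
\def\const{\mathrm{const}}
\def\eps{\varepsilon}
\begin{document}
\title{A H\"older Levi-flat hypersurface in the complex projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We construct a closed, embedded, H\"older continuous real hypersurface
in the complex projective plane which is laminated by holomorphic curves.
It follows that every projective surface contains a topological Levi-flat
hypersurface without compact leaves.
\end{abstract}

A compact subset $M$ of a complex surface is called laminated if
each of its points has a coordinate neighborhood in which $M$ is a union
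of disjoint graphs of holomorphic functions $z\mapsto f(\lambda,z)$,
depending continuously on a parameter $\lambda$. These graphs fit together
into Riemann surfaces, the leaves. When $\lambda$ runs over an open real
interval, $M$ is a topological $3$-manifold, and we call it a topological
Levi-flat hypersurface.

Eremenko and Gabrielov \cite{EG} showed that, as far as tangencies are
concerned, laminations which are merely continuous in $\lambda$ behave like
holomorphic foliations. Here we consider a global question:
whether such a lamination can form a closed hypersurface in the
projective plane $\PP^2$.
\vspace{.1in}

\noindent
{\bf Theorem.} {\em For every $\theta\in(0,1)$ there exist a closed connected
smooth $3$-manifold $M_0$ with an Anosov flow, and an embedding
$\Psi:M_0\to\PP^2$, H\"older with exponent $\theta$, such that
$M=\Psi(M_0)$ is a topological Levi-flat hypersurface. Its leaves are the
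images of the weak stable leaves of the flow, and the tangent line to the
leaf is a Lipschitz function on $M$.}
\vspace{.1in}

The leaves are planes and cylinders, so none is compact.
The complement of $M$ has two components. Both are pseudoconvex, hence
Stein by \cite{T}.
\vspace{.1in}

\noindent
{\bf Corollary.} {\em Every smooth projective surface contains a topological
Levi-flat hypersurface without compact leaves.}
\vspace{.1in}

The question of Levi-flat hypersurfaces in $\PP^n$ came from the study of
minimal sets of foliations \cite{CLS,Ce}. For $n\geq3$ there are none which are
real analytic \cite{LN}, smooth \cite{Siu} or Lipschitz \cite{CS}.
For $n=2$ see the survey \cite{Sh}. Ghys \cite{G} asked whether $\PP^2$
contains any lamination other than an algebraic curve; see also \cite{DK}.
The Theorem answers this question too. For laminations in projective
spaces of higher dimension see \cite{De,FSW}, and for Levi-flat hypersurfaces
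of Anosov type see \cite{DD}. We do not claim that $M$ is of class $C^1$, and
we prove nothing about smooth Levi-flat hypersurfaces or about minimal sets of
holomorphic foliations.

Our building block is the classical Levi-flat circle bundle over a hyperbolic
Riemann surface \cite{DO}. The idea of assembling Anosov flows from pieces of
geodesic flows is due to Handel and Thurston \cite{HT}, and the arrangement of
curves along a plane graph is taken from tropical geometry \cite{Mi}.
\vspace{.1in}

{\em Proof}. In steps 1--3 we show that an approximately Levi-flat
hypersurface of a certain kind can be corrected to an exact one.
In steps 4--8 we construct the approximate hypersurface, as a thin tube around a
curve. Such a tube requires the normal and canonical bundles of the curve to
have equal degrees, which never happens for a smooth closed curve in $\PP^2$.
We use instead a branched curve, in which two parallel cylinders merge
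into one. The piece which performs the merging is described in step 5.
\vspace{.1in}

1. Let $\HH=\{z=x+iy:y>0\}$, with its hyperbolic metric. Our model is
$\HH\times\C$, with coordinates $(z,w)$ and
$$\alpha_0=dz/y,\qquad \beta_0=y\,dw,\qquad \rho_0=y\,\Im w.$$
A {\em triple} on an open subset $V$ of a complex surface consists of two smooth
complex $1$-forms $\alpha,\beta$ and a smooth real function $\rho$. We consider
triples depending, together with $V$, on a parameter $\eta\to0$.
Convergence of smooth objects will mean uniform convergence with all
derivatives on compact sets.

A family of triples is {\em flat} if every sequence $\eta\to0$, with any
points $m=m_\eta\in\{\rho=0\}$, has a subsequence with the following
property. There are local diffeomorphisms into $V$, defined on open sets
exhausting $\HH\times\C$ and sending $(i,0)$ to $m$, such that the pull-backs of
$\alpha,\beta,\rho$ and of the complex structure converge to
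$\alpha_0,\beta_0,\rho_0$ and the standard complex structure.
We call these maps {\em charts}. They need not be holomorphic or injective.
As the points $m_\eta$ are arbitrary, one can choose charts at all points of
$\{\rho=0\}$ so that the convergence is uniform with respect to the point.
All terms $o(1)$ below are uniform in this sense.
\vspace{.1in}

\noindent
{\bf Lemma 1}. {\em Suppose that the sets $M_0=\{\rho=0\}$ of a flat family are
compact, and let $\theta<1$. Then for small $\eta$ there are an Anosov flow on
$M_0$ and an embedding $\Psi:M_0\to V$ with the properties stated in the
Theorem.}
\vspace{.1in}

We may replace $\alpha,\beta$ by their $(1,0)$-parts, and $V$ by the set where
these are independent. We give $V$ the metric $|\alpha|^2+|\beta|^2$.

Consider the vector field on $M_0$ on which $\alpha=i$ and $\Re\beta=0$.
In the model it is $y\,\partial/\partial y$. So the derivative of its time-one
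map, in the coframe $(\Re\alpha,\Im\alpha,\Re\beta)$, is
$\mathrm{diag}(e^{-1},1,e)+o(1)$. By the cone criterion the flow is Anosov, and its
unstable direction tends to the real $w$-axis. Take charts along an orbit at
integer times. The maps induced by the flow between consecutive sections
$y=1$ converge uniformly to $(x,w)\mapsto(x/e,ew)$. The local stable manifolds
of such a sequence of maps depend continuously on the maps in every $C^k$
topology (the Hadamard--Perron theorem, see \cite[\S6.2]{KH}). Hence, in the
charts, the weak stable leaves converge to the planes $w=\const$.
\vspace{.1in}

2. Let $W$ be the universal covering of a weak stable leaf, with the metric
$|\alpha|$. It is complete and has curvature $-1+o(1)$. The charts give
coordinates $z$ on arbitrarily large balls in $W$, and the changes of these
coordinates converge to maps $z\mapsto az+b$, $a>0$, $b\in\R$.

For $u\in\C$, let $E_u$ be the real vector field with $\alpha(E_u)=0$ and
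$\beta(E_u)=u$. For a small function $u$ on $W$, let $\Psi_u(m)$ be the image of
$m$ under the time-one map of $E_{u(m)}$. In the model, $\Psi_u$ parametrizes
the graph $w=u/y$. We look for two small complex functions $u,h$ on $W$ such that
\begin{equation}\label{sys}
\alpha\wedge\beta=0,\qquad
\left(dh-\beta-\tfrac i2h\alpha\right)\wedge\bar\alpha=0,
\end{equation}
where $\alpha,\beta$ are pulled back by $\Psi_u$. The first equation says that
$\beta=q\alpha$ for a function $q$, that is, $\Psi_u(W)$ is an immersed
holomorphic curve. The second one is a normalization. It selects one of the many
holomorphic curves near $W$, and it will force the selected curves to be disjoint.

Dividing (\ref{sys}) by the form $\alpha\wedge\bar\alpha$ of $W$, we obtain a first
order system $\Phi(u,h)=0$. In the charts $\Phi$ converges to the linear elliptic
operator
$$D_0(u,h)=\left(y^2(u/y)_{\bar z},\ \ yh_z-\tfrac i2h-y^2(u/y)_z\right),$$
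which is invariant under $z\mapsto az+b$. In the model, $q=y^2(u/y)_z$.
We write $C^{1/2}$ and $C^{3/2}$ for the spaces of functions with uniformly bounded
H\"older norms on unit balls.
\vspace{.1in}

\noindent
{\bf Lemma 2}. {\em a) If $D_0(u,h)=0$ in $\HH$ and
$|h|\leq C(1+y)e^{\eps\,\dist(i,z)}$ with $\eps<1/4$, then $h=0$ and $u/y$ is
constant.

b) The operator $D_0:C^{3/2}\to C^{1/2}$ is invertible.}
\vspace{.1in}

Direct computation gives
$$4y^3\partial_{\bar z}\left(y^{-2}\left(yh_z-\tfrac i2h\right)\right)=Ph,
\qquad P=(y\partial_x-i)^2+y^2\partial_y^2-1.$$
Here $P+1$ is the Laplacian of a unitary connection. So, with $\Delta$ the
hyperbolic Laplacian, Kato's inequality gives
\begin{equation}\label{kato}
\Delta|h|\geq|h|-|Ph|\quad\mbox{where }h\neq0.
\end{equation}

In a), the function $u/y$ is holomorphic, so $Ph=0$.
The function $g=\log(|z+i|^2/y)$ satisfies $\Delta g=1$, $|\nabla g|\leq1$ and
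$g=\dist(i,z)+O(1)$. Therefore $G=(1+y)e^{g/4}$ satisfies
$\Delta G\leq\frac{13}{16}G$, and $|h|/G\to0$ at infinity. By (\ref{kato}),
$|h|/G$ cannot have a positive maximum. So $h=0$, and then $(u/y)_z=0$.

In b), injectivity follows from a). Let us solve $D_0(u,h)=(g_1,g_2)$.
Using an invariant, properly supported parametrix, we may assume that all covariant
derivatives of $g_1,g_2$ are bounded. The weighted Cauchy integral
$$u(z)=-\frac{4y}{\pi}\int_\HH\frac{g_1(a)\,dA(a)}{(z-a)(z-\bar a)^2},$$
where $dA$ is the Euclidean area, is bounded and solves the first equation.
This reduces the problem to $g_1=0$. Solve
$Ph=4y^3\partial_{\bar z}(g_2/y^2)$ in large discs with zero boundary values.
By (\ref{kato}) the solutions are unique, hence exist, and they are uniformly bounded.
In the limit we obtain a bounded solution in $\HH$. Then
$y^{-2}(yh_z-\frac i2h-g_2)$ is holomorphic and $O(y^{-2})$. Integrating it from
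$i\infty$ along vertical lines, we obtain a holomorphic primitive which is $O(1/y)$,
and we take it for $u/y$. Schauder estimates complete the proof of Lemma 2.
\vspace{.1in}

Let $D$ be the derivative of $\Phi$ at $0$. We claim that for small $\eta$ the
operator $D:C^{3/2}(W)\to C^{1/2}(W)$ has an inverse, bounded independently of
$\eta$ and $W$. Suppose that $\|X\|=1$ and $\|DX\|\to0$ along a sequence $\eta\to0$.
By Schauder estimates, $\sup|X|$ stays away from zero. Taking charts at points
where half of this supremum is exceeded, we obtain in the limit a non-zero bounded
solution of $D_0X=0$, which is impossible. Thus $\|X\|\leq C\|DX\|$.

For surjectivity, take a maximal $1$-separated set $\{m_j\}\subset W$ and a
partition of unity $\{\psi_j\}$, with bounded derivatives, subordinate to the balls
of radius $2$ about the $m_j$. Let $\chi_j$ be cut-off functions, also with bounded
derivatives, equal to $1$ in the ball of radius $r$ about $m_j$ and to $0$ outside
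the ball of radius $r+1$. Here $r\to\infty$ slowly as $\eta\to0$.
Given $g\in C^{1/2}(W)$ of norm one, put $X_j=D_0^{-1}(\chi_jg)$ in the chart
at $m_j$. Then
$$D\sum\psi_jX_j-g=\sum\psi_j(DX_j-g)+\sum[D,\psi_j]X_j.$$
The first sum is $o(1)$ in $C^{1/2}$. The commutators are multiplication operators
with sum zero, so the second sum is controlled by the local $C^1$ norms of
$X_j-X_k$ for neighboring $m_j,m_k$. These norms are $o(1)$: along any subsequence
for which $g,X_j,X_k$ converge, the limits of $X_j$ and $X_k$ are bounded solutions of
the same model equation, and they coincide by Lemma 2. So $D$ has an approximate
right inverse, and the claim follows.

As $\Phi(0)=o(1)$ and the second derivative of $\Phi$ is uniformly bounded near $0$,
the system (\ref{sys}) has exactly one solution in a fixed small ball of
$C^{3/2}(W)$. By elliptic regularity, $u,h,q$ are $o(1)$ together with all
derivatives along $W$. By uniqueness they descend to the leaf. Doing this for all
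leaves, we obtain functions $h,q$ on $M_0$ and a map $\Psi:M_0\to V$, which moves
points by $o(1)$ and immerses each leaf as a holomorphic curve.
\vspace{.1in}

3. Fix $\eps\in(0,1/4)$ with $1-3\eps>\theta$. We show that for small $\eta$
\begin{equation}\label{lip}
|h(m_1)-h(m_2)|+|q(m_1)-q(m_2)|\leq\eps\,\dist(\Psi(m_1),\Psi(m_2))
\end{equation}
for all $m_1,m_2\in M_0$.

In a chart, our holomorphic curves are graphs $w=f(z)$, and we regard $h,q$ on them
as functions of $z$. The equation $\beta=q\alpha$ expresses $df$ as a smooth
function of $(z,f,q)$, which converges to $q\,dz/y^2$. So for two such graphs we
have, on compact sets,
\begin{equation}\label{diff}
d(f_1-f_2)=(q_1-q_2)\frac{dz}{y^2}+o(1)\left(|f_1-f_2|+|q_1-q_2|\right).
\end{equation}

Let $\delta$ be the supremum of the left side of (\ref{lip}) minus the right side,
and suppose that $\delta>0$ for a sequence $\eta\to0$. Choose $m_1,m_2$ for which
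this difference exceeds $\delta/2$, and let $d=\dist(\Psi(m_1),\Psi(m_2))$. Then
$\delta,d\to0$. Lifting a short path between the two points to the chart at $m_1$,
we obtain two graphs $f_1,f_2\to0$. By the definition of $\delta$,
\begin{equation}\label{cone}
|h_1-h_2|+|q_1-q_2|\leq(\eps+o(1))\,y\,|f_1-f_2|+\delta
\end{equation}
on compact sets. Put
$$(f,h,q)=(f_1-f_2,\ h_1-h_2,\ q_1-q_2)/(d+\delta).$$
The $z$-coordinates of the two chosen points tend to $i$ and differ by $O(d+\delta)$,
while the derivatives of $f_2,h_2,q_2$ are $o(1)$. So at the first of these
$z$-coordinates we have $f=O(1)$ and $|h|+|q|\geq\eps-o(1)$.
By (\ref{diff}), (\ref{cone}) and Gronwall's inequality, $f,h,q$ are locally bounded.
Subtracting the equations (\ref{sys}) for the two graphs, we see that $(f,h)$
satisfies a linear elliptic system whose coefficients converge to those of the model.
So a subsequence converges, and the limit satisfies
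$$D_0(yf,h)=0,\quad q=y^2f_z,\quad |h|+|q|\leq\eps y|f|+1,\quad
|h(i)|+|q(i)|\geq\eps.$$
The hyperbolic norm of $df$ is at most $\eps|f|+1/y$, and the integral of $1/y$
along the geodesic from $i$ to $z$ is at most $1+1/\Im z$. Gronwall's inequality
gives $y|f|\leq C(1+y)e^{\eps\,\dist(i,z)}$. Now Lemma 2 a) gives $h=q=0$.
This contradiction proves (\ref{lip}).

Let $m_1\neq m_2$ be joined by a short arc of a strong unstable curve. The length of
the image of this arc at time $n$ is $l_n=l_0e^{(1+o(1))n}$. As long as $l_n\leq1$,
the local leaves through its two ends give two graphs $f_1,f_2$ in the chart at the
first end. Put $d_n=|f_1(i)-f_2(i)|=l_n+o(1)$. By (\ref{lip}) and (\ref{diff}),
\begin{equation}\label{gr}
|d(f_1-f_2)|\leq(\eps+o(1))\,|f_1-f_2|\,|dz|/y.
\end{equation}
The passage to the next chart converges to $(z,w)\mapsto(z/e,ew)$. Therefore
$e^{1-2\eps}d_n\leq d_{n+1}\leq e^{1+2\eps}d_n$. At the last time when $l_n\leq1$,
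both $l_n$ and $d_n$ are comparable to $1$. It follows that
\begin{equation}\label{hol}
C^{-1}l_0^{1+3\eps}\leq d_0\leq C\,l_0^{1-3\eps}.
\end{equation}

The point $\Psi(m)$ is the intersection of the corresponding graph with a
transversal disc depending smoothly on $m$. So the upper estimate in (\ref{hol})
shows that $\Psi$ is H\"older with exponent $\theta$ along unstable curves. It is
Lipschitz along the leaves, hence H\"older on $M_0$.

Suppose that $\Psi(m_1)=\Psi(m_2)$. Then the two graphs meet in the chart at $m_1$,
so they coincide by (\ref{gr}). The local leaf of $m_2$ meets the local unstable
curve of $m_1$, and by the lower estimate in (\ref{hol}) it must do so at $m_1$.
On one local leaf $\Psi$ is injective in the chart, so $m_1=m_2$.
Thus $\Psi$ is an embedding, and its image is locally a union of disjoint holomorphic
discs, parametrized by an unstable arc. Their tangent lines $\beta=q\alpha$ are
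Lipschitz by (\ref{lip}). This proves Lemma 1.
\vspace{.1in}

4. It remains to find in $\PP^2$ a flat family with compact non-empty zero sets;
then we take a component of $M_0$. From now on we omit a magnifying factor from
the notation, and call $(\alpha,\beta,\rho)$ flat when
$(\alpha,\beta/\eta,\rho/\eta)$ is flat in the sense of step 1. Triples are
considered only in neighborhoods of their zero sets covered by the charts.

Let $t\in\HH$, $s=\Im t$, $p\in\C$. For a rational function $R(p)$ put
$F=1/R'$, $B=\Im p/\Im R$ and $\mu=1-2is\,\partial B/\partial p$, and define
\begin{equation}\label{tr}
\alpha=\frac{dt}{s\mu},\qquad\beta=s\mu\,(dp-F\,dt),\qquad\rho=s\,(\Im p-sB).
\end{equation}
In the coordinates $z=p$, $w=R(p)-t$ we have $\rho=sB\,\Im w$ and
$\beta=s\mu F\,dw$. On the zero set $sB=\Im p$, and differentiation of the two
expressions for $\rho$ in $p$ gives $\mu F=B$ there. Thus $\beta$ is a multiple of
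$dw$, $\rho$ is a multiple of $\Im w$, and
\begin{equation}\label{ex}
\beta=\beta_0,\quad d\rho=d\rho_0,\quad\alpha\equiv\alpha_0\pmod{dw}
\qquad\mbox{at the points where }\Im w=0.
\end{equation}
Substituting $\eta w$ for $w$, we obtain charts in which
$(\alpha,\beta/\eta,\rho/\eta)$ converges to the model.

First take $R=-1/p$, so that $F=p^2$, $B=|p|^2$ and $\mu=1-2is\bar p$.
For a Riemann surface $C$, let $A(C)$ be the bundle of affine connections. A local
coordinate $t$ on $C$ gives coordinates $(t,p)$ on $A(C)$, and if $\tilde t=f(t)$ then
\begin{equation}\label{con}
p=f'\tilde p+\frac{f''}{2f'}.
\end{equation}
For an automorphism $f$ of $\HH$ one finds $\tilde s=|f'|s$, $\tilde\mu=\mu f'/|f'|$
and $dp-p^2dt=f'(d\tilde p-\tilde p^2d\tilde t)$. Also $\rho=(1-|\mu|^2)/4$. So the
triple is invariant under these automorphisms, which act transitively on its zero
set. It therefore descends to $A(C)$ for every hyperbolic surface $C$, and it is flat,
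uniformly in $C$. We call it the {\em tube} over $C$. On the zero set of the tube
over $\HH$ we have $|p|\leq1/s$. The coordinates $(t,p)$, where $t$ is a
uniformizing coordinate sending a given point of $C$ to $i$, will be called
normalized.

The image of the tube over $\HH$ under $(t,p)\mapsto(t,v)=(t,v_0+gp)$ is the
{\em cusp} with axis $v_0\in\C$ and factor $g\in\C^*$. It is invariant under
real translations of $t$. We need three operations.

{\em Gluing.} Two flat families are {\em close} in a zone $s_0\leq s\leq2s_0$ if
both converge to the model in the charts of one of them centered in this zone.
One of the two will always be a cusp, so that a cut-off function of $s/s_0$ has
bounded derivatives in these charts. Interpolating with such a function, we pass from
one triple to the other, and the result is flat.

{\em Negligible changes.} We fix $\eta$ first, and then choose other parameters one
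after another. A change of a tube, or of the complex structure near it, is negligible
if it tends to zero uniformly in normalized coordinates as the parameter being chosen
tends to its limit. We fix the parameter so that the change is less than $\eta^2$,
with derivatives of order up to $1/\eta$, within distance $1/\eta$ in $C$ of the
region concerned. Magnification multiplies errors by $O(1/\eta)$, so the new family
is flat and close to the old one.

{\em Slow changes.} Let $\chi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Replace the factor $g$ of a cusp by
$$g\exp\left(a\,\chi\left(A^{-1}\log(s/s_0)\right)\right),\qquad a\in\C.$$
The map $(t,p)\mapsto(t,v)$ is no longer holomorphic, but it changes the complex
structure by $O(|a|/A)$ in normalized coordinates, which is negligible as
$A\to\infty$. So along a sufficiently long part of a cusp we can change the factor
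from $g$ to $ge^a$. In the same way we can multiply $\beta$ and $\rho$ by a function
which changes slowly from $1$ to $2$.
\vspace{.1in}

5. Now take $R=-p/(p^2-1)$ in (\ref{tr}). Then
$$F=p^2-3+\frac4{p^2+1},\qquad
B=\frac{|p^2-1|^2}{1+|p|^2}=|p|^2+\frac{1-|p|^2-2\,\Re p^2}{1+|p|^2}.$$
The zero set is a smooth hypersurface. Its section at a fixed $t$ is one closed curve
for $s<1/2$, and two closed curves, through $p=1$ and $p=-1$, for $s>1/2$.
On the zero set $|\mu|=|p^2+1|/(1+|p|^2)$, so the formulas (\ref{tr}) are singular
there only for $(s,p)=(1/2,i)$. Near these points we use $\alpha_0,\beta_0$ in the
coordinates $(z,w)$, joined to (\ref{tr}) by a cut-off function of $(s,p)$.
This preserves (\ref{ex}). We call the resulting triple the {\em fork}.
It is invariant under real translations of $t$.
\vspace{.1in}

\noindent
{\bf Lemma 3}. {\em The fork is flat at the points with $s\geq\eta^{2/3}$.
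In the zone $\eta^{2/3}\leq s\leq2\eta^{2/3}$ it is close to the cusp with axis $0$
and factor $1$. In the zone $\eta^{-2}\leq s\leq2\eta^{-2}$ it is close to the pair
of cusps with axes $\pm1$ and factor $1/2$, with their $\beta$ and $\rho$ divided
by $2$.}
\vspace{.1in}

Consider a sequence of points $(is_0,p_0)$ of the zero set. After passing to a
subsequence, there are three cases.

Suppose that $s_0$ has a limit in $(0,\infty)$. We may assume that $p_0$ converges.
If its limit is not $\pm1$, the charts are provided by (\ref{ex}). Otherwise use the
coordinates $z=t$, $w=1/(2t-2R(p))$ near the leaf $p=\pm1$. Again $\beta$ is a
multiple of $dw$ and $\rho$ is a multiple of $\Im w$. Along this leaf $\mu=1$ and
$dw=dp$, so the relations (\ref{ex}) hold on $w=0$. The $w$-coordinates $w_0$ of our
points are real and tend to $0$, and the substitution of $w_0+\eta w$ for $w$ gives
the charts.

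Suppose that $s_0\to\infty$, so that $p_0\to\pm1$. Use the coordinate
$\hat p=-1/R=p-1/p$, and let $\hat\alpha,\hat\beta,\hat\rho$ be the tube over $\HH$ in
the coordinates $(t,\hat p)$. Then
$$\alpha=\frac{\hat\mu}{\mu}\,\hat\alpha,\qquad
\beta=\frac{\mu}{\hat\mu}\,\frac{p^2}{p^2+1}\,\hat\beta,\qquad
\rho=\frac{|p|^2}{1+|p|^2}\,\hat\rho.$$
In the normalized coordinates $(t/s_0,s_0\hat p)$ the three coefficients converge to
$1$, $1/2$, $1/2$, which gives flatness. Replacing $\hat p$ by $2(p\mp1)$ changes the
normalized coordinates by $O(1/s_0)$. This is $o(\eta)$ when $s_0\geq\eta^{-2}$, and
the last statement of the lemma follows.

Suppose finally that $s_0\to0$ and $s_0\geq\eta^{2/3}$, so that $\eta/s_0\to0$.
As $B-|p|^2$ is bounded, there is a point $\tilde p_0=p_0+O(s_0)$ on the circle
$\Im p=s_0|p|^2$. Put $t=s_0\tau$, and let $p(\tau,w)$ and $\tilde p(\tau,w)$ be the
solutions of
$$dp/dt=F(p),\qquad d\tilde p/dt=\tilde p^2,$$
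equal to $p_0+\eta w/s_0$ and $\tilde p_0+\eta w/s_0$ at $\tau=i$. The maps
$(\tau,w)\mapsto(t,\tilde p)$ are charts of the cusp, up to a rotation of $w$ and an
automorphism of $\HH$ fixing $i$. We compare them with the maps
$(\tau,w)\mapsto(t,p)$, on a compact subset of $\HH\times\C$.

There $\tilde p=O(1/s_0)$, $\tilde p$ stays away from $\pm i$, and $1+|\tilde p|$ is
comparable to $1+|p_0|$. Away from $\pm i$, the function $F-p^2$ and its derivative
are bounded. By Gronwall's inequality,
\begin{equation}\label{near}
p-\tilde p=O(s_0),\qquad
\frac{s_0}{\eta}\,p_w=\exp\int_{is_0}^tF'(p)\,dt
=\frac{s_0}{\eta}\,\tilde p_w\,(1+O(s_0)).
\end{equation}
These functions are holomorphic, so the estimates may be differentiated, and all
derivatives of $p$ are $O(1+|p|)$. The derivatives of order $k$ of $B-|p|^2$ are
$O((1+|p|)^{-k})$. Hence $\mu(t,p)$ differs from the function $\mu$ of the cusp at
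$(t,\tilde p)$ by $O(s_0)$, with all derivatives. The pull-backs of the forms are
$$\alpha=\frac{d\tau}{\mu\,\Im\tau},\qquad
\frac\beta\eta=\mu\,\Im\tau\,\frac{s_0}{\eta}\,p_w\,dw,$$
so they have the same limits for the fork as for the cusp. In both cases $\rho$
vanishes at $w=0$, and $d\rho=\Im\beta$ for fixed $\tau$. So the functions $\rho/\eta$
also have the same limit, and the fork is flat. If moreover $s_0\leq2\eta^{2/3}$,
then $s_0=o(\eta/s_0)$, and (\ref{near}) gives $p(\tau,w)=\tilde p(\tau,w+o(1))$.
The two charts then differ by a map converging to the identity, so the triples are
close. This proves Lemma 3.
\vspace{.1in}

6. We work in $T=\C^2/\Z^2$, with points $\x=(x_1,x_2)$ and functions
$X=e^{-2\pi ix_1}$, $Y=e^{-2\pi ix_2}$. Put
$$P_0=(0,0),\qquad P_1=(1,0),\qquad P_2=(0,1),$$
$$\ve_0=3(-2,-1),\qquad\ve_1=5(2,-1),\qquad\ve_2=4(-1,2),$$
so that $\ve_0+\ve_1+\ve_2=0$. Consider the triangle with vertices $LP_j$, where $L$ is
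large, and the three disjoint rays from $LP_j$ in the directions $\ve_j$, which we
call legs. The map $\x\mapsto\Im\x$ will send our hypersurface to a neighborhood of
this graph. In this step and the next, everything depends smoothly on three parameters
$\zeta_0,\zeta_1,\zeta_2$ on the unit circle, and all estimates are uniform in them.

For small $c>0$, consider the following smooth curves in $T$, with holomorphic forms
without zeros:
$$\begin{array}{ll}
C_0:\ XQ(Y)=Y^2,\qquad&\omega_0=Y\,dY/Q(Y),\\
C_1:\ XY^2=Y-1,&\omega_1=dY/(Y-1),\\
C_2:\ X^2Y=X-1,&\omega_2=dX/(X-1),
\end{array}$$
where $Q(Y)=Y^2-2Y\cos(2\pi c\zeta_0)+1$. They are spheres with $4$, $3$ and $3$
punctures. At each puncture $\Im\x$ tends to infinity in the direction of a primitive
vector $\va\in\Z^2$. For $C_j$ these directions are $P_k-P_j$, $k\neq j$, and that of
$\ve_j$; the curve $C_0$ has two ends in the direction $P_1-P_0$.

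For each direction choose $\vb\in\Z^2$ with $\det(\va,\vb)=1$, taking opposite vectors
for opposite directions, and write $\x=t\va+v\vb$. Thus $v=\det(\va,\x)$.
The end is a graph $v=v_\infty+O(e^{-2\pi s})$ over $t\in\C/\Z$, $s=\Im t\to+\infty$.
On the legs $v_\infty$ is independent of the parameters. On the sides of the triangle
$v_\infty=0$, except for the two parallel ends of $C_0$, where
$v_\infty=\pm c\zeta_0$. Further,
$\omega_j/dt=\const\cdot e^{2\pi ikt}(1+O(e^{-2\pi s}))$ with an integer $k$. On the
sides $k=0$, because $\omega_j$ has simple poles there. Let $k_j$ be the value of $k$
on the leg.

Using the primitives of $\omega_j$ as local coordinates, identify $A(C_j)$ with
$C_j\times\C$. Choose a smooth map $\mathbf{n}:C_j\to\C^2$ such that
$\det(\,\cdot\,,\mathbf{n})=\omega_j$ on the tangent bundle of $C_j$, and
$\mathbf{n}=(\omega_j/dt)\vb$ near each puncture. Place the tube over $C_j$ in $T$
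by the map
\begin{equation}\label{emb}
(\x,p)\mapsto\x+\kappa_j\zeta_jp\,\mathbf{n}(\x),\qquad\kappa_j>0.
\end{equation}
On the ends this map is holomorphic. By (\ref{con}), it has there the form
$$v=v_\infty+\kappa_j\zeta_j(p-\pi ik)+O(e^{-2\pi s}),$$
where now $p$ is the coordinate associated with $t$. On the remaining compact part,
the change of the complex structure is negligible as $\kappa_j\to0$, because
$\mathbf{n}$ defines a holomorphic section of the normal bundle without zeros.
For small $\kappa_j$, the map (\ref{emb}) embeds a neighborhood of the zero set of the
tube.

We remove the displacements $-\pi ik_j\kappa_j\zeta_j$ on the legs by translating the
three tubes by vectors $\vd_j\in\C^2$. We require that
$\det(\va,\vd_j)=\pi ik_j\kappa_j\zeta_j$ on the $j$-th leg, and that
$\det(P_j-P_k,\vd_j-\vd_k)=0$ on each side. These six linear equations have a unique
solution. Indeed, a solution of the homogeneous system has the form
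$\vd_0=a_0(2,1)$, $\vd_1=a_1(2,-1)$, $\vd_2=a_2(-1,2)$ with $a_0=-a_1$, $2a_0=-a_2$ and
$a_1=a_2$, so it is zero. In particular $\vd_j=O(\max\kappa_k)$.

Near a puncture, $C_j$ has a uniformizing coordinate $t+\const+O(e^{-2\pi s})$.
A bounded shift of $t$ changes the normalized coordinates by $O(1/s)$. So in the zone
$S_j\leq s\leq2S_j$ each end differs negligibly from a cusp, as $S_j\to\infty$, and we
glue it to this cusp. The choice of $S_j$ depends only on $\eta$, $C_j$, $\kappa_j$ and
a bound for $\vd_j$.

Finally translate the $j$-th tube, together with the origin of its coordinates
$(t,v)$, by $iLP_j$. We have obtained three flat triples. The ends of the $j$-th one
are cusps with factor $\kappa_j\zeta_j$. On the legs, their axes do not depend on the
$\zeta$'s. On a side, the coordinates of the two vertices are related by
$(t,v)\mapsto(iL-t,-v)$, and the axes coming from the two vertices coincide, with one
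exception. On the side $P_1P_0$ one axis $v_0$ comes from $P_1$, and two axes
$v_0\pm c\zeta_0$ come from $P_0$.
\vspace{.1in}

7. Now we join the ends along the sides, and specify the order of the parameters.
After $\eta$, choose $\kappa_1=\kappa_2=\kappa$, and then $S_1,S_2$.

Follow the side from $P_1$ to $P_0$. By a slow change, pass from the factor
$\kappa\zeta_1$ to $\kappa\zeta_0$. Take $\sigma$ so large that this is completed
before $s=\sigma\eta^{2/3}$, and place the fork by the map
$$(t,p)\mapsto(\sigma t,\ v_0+\kappa\zeta_0p/\sigma).$$
The tube over $\HH$ is invariant under $(t,p)\mapsto(\sigma t,p/\sigma)$. So by Lemma 3
we can glue our cusp to the fork at $s=\sigma\eta^{2/3}$, and at $s=\sigma\eta^{-2}$
glue the fork to two cusps with axes $v_0\pm\kappa\zeta_0/\sigma$ and factor
$\kappa\zeta_0/2$.

Only now do we fix $C_0$, by putting $c=\kappa/\sigma$. Choose $\kappa_0$ much smaller
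than $c$, and then $S_0$. On both cusps coming out of the fork, slowly multiply $\beta$
and $\rho$ by $2$ and decrease the factor to $\kappa_0\zeta_0$. They remain disjoint,
since their widths are $O(\kappa/s)=O(c\eta^2)$.

On each of the two other sides we make one slow change, so that the factors at its two
ends become equal. On every side, the slow change uses a value of
$\arg(\zeta_j/\zeta_k)$. We allow any value in $[-2\pi,2\pi]$; the triple depends on this
choice only in the region of the change.

Let $S$ exceed all values of $s$ used so far, and choose $L$ much larger than $S$.
On each side the cusps now face each other in pairs, with the same axis and the same
factor $g$. The tube over the strip $0<\Im t<L$ is invariant under real translations
and under $(t,p)\mapsto(iL-t,-p)$, and it converges to the tube over $\HH$ as
$L\to\infty$. Place it with the same axis and factor, and glue it to the two cusps in
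their zones $S\leq s\leq2S$. Its width is $O(|g|/\min(s,L-s))$.

The different pieces meet only where they have been glued. Indeed, beyond $s=S_j$ the
ends at a vertex are separated by the map $\Im\x$, except for the two parallel ones,
which are thinner than the distance between their axes; and the vertices are far apart.
We have obtained a flat triple in $T$, whose zero set is compact except for three
cusps along the legs.
\vspace{.1in}

8. To close these cusps we pass to a covering of $T$, and let the $\zeta_j$ vary slowly.
Let $\Lambda\subset\Z^2$ be the lattice spanned by $\ve_1,\ve_2$, and let
$T_N=\C^2/N\Lambda$. The integer $N$ is our last parameter. The map
$$N(a_1\ve_1+a_2\ve_2)\mapsto[1:e^{2\pi ia_1}:e^{2\pi ia_2}]$$
identifies $T_N$ with the complement of three lines in $\PP^2$. Since
$\ve_0=-\ve_1-\ve_2$, each leg leads to one of these lines.

Consider the linear forms on $\R^2$ with coefficients
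$$\ell_0=\frac{(-47,74)}{60},\qquad\ell_1=\frac{(-47,-106)}{60},\qquad
\ell_2=\frac{(133,74)}{60}.$$
They satisfy
\begin{equation}\label{forms}
(\ell_j-\ell_k)(P_j-P_k)=0,\qquad
\big(\ell_j(\ve_k)\big)=
\left(\begin{array}{rrr}1&-14&13\\10&1&-11\\-17&16&1\end{array}\right).
\end{equation}
What matters in this matrix is that it is integral and has ones on the diagonal.
The purpose of the fork was to make the existence of such forms possible.
By integrality, the functions
$$\zeta_j(\x)=\exp\left(-2\pi i\,\ell_j(\Re\x)/N\right)$$
are well defined on $T_N$.

Lift the triples of step 7 to $T_N$, and at each point $\x$ take the one with parameters
$\zeta_j(\x)$. This requires a continuous value of $\arg(\zeta_j/\zeta_k)$ along the side
$P_jP_k$. Our pieces there lie in the set $|v|<1/4$. By the first relation in
(\ref{forms}), on each component of the preimage of this set the ratio $\zeta_j/\zeta_k$
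is independent of $t$, and so it varies by $O(1/N)$. Hence it has a continuous argument
with values in $[-2\pi,2\pi]$. We choose one on each component.

The derivatives of $\zeta_j(\x)$ are $O(1/N)$, and all other parameters are fixed.
So on any part of $T_N$ where $\Im\x$ is bounded, the new triple differs negligibly,
near each point, from the triple with the $\zeta_j$ frozen at this point. We keep it
up to the zones $S\leq s\leq2S$ on the legs.

On the $j$-th leg write $\ve_j=n_j\va$ and $\nu=2\pi/(Nn_j)$. Let $v_0$ be a lift of the
axis. The corresponding component of a neighborhood of the lifted leg is given by
$t\in\C/Nn_j\Z$, $s>S/2$, $|v-v_0|<1/4$. The functions $Z=e^{i\nu t}$ and $v$ are
coordinates on $\PP^2$ near the line to which the leg leads, and this line is $Z=0$.
Different components remain disjoint after their points on this line are added.
Since $\ell_j(\ve_j)=1$, we have for bounded $s$
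$$\zeta_j(\x)=\gamma e^{-i\nu t}(1+O(1/N)),$$
with a constant $\gamma$ of modulus one.

Take the tube over the disc $|Z|<1$. Let $\tilde p$ be its fiber coordinate associated
with $Z$, and $p$ the one associated with $t$. By (\ref{con}),
$p-i\nu/2=i\nu Z\tilde p$. Place the part $s>S/2$ of this tube, including the fiber
over $Z=0$, in $\PP^2$ by the formula
$$v=v_0+\kappa_j\gamma e^{-i\nu t}(p-i\nu/2)=v_0+i\nu\kappa_j\gamma\,\tilde p.$$
The second expression shows that this is a holomorphic embedding, also at $Z=0$.
On the zero set $|\tilde p|\leq1/(1-|Z|)$, so $|v-v_0|=O(\kappa_j(\nu+1/s))$ is small.
As $N\to\infty$, the tube over the disc converges, in the coordinates $(t,p)$, to the
tube over $\HH$. So the first expression shows that in the zone $S\leq s\leq2S$ it
differs negligibly from the triple already constructed: near each point both are
negligible changes of the same cusp. We glue them in this zone.

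After this has been done on all components of the three legs, we have a flat family in
$\PP^2$ with compact non-empty zero sets. An application of Lemma 1 completes the proof
of the Theorem.
\vspace{.1in}

{\em Proof of the Corollary}. Take $M$ with $\theta>3/4$. Its lift to the projectivized
tangent bundle of $\PP^2$, given by the tangent lines of the leaves, is a Lipschitz
image of $M$. So $M$ and its lift have Hausdorff dimension at most $3/\theta<4$.

Let $\pi$ be a finite map of the given surface onto $\PP^2$, with branch curve $\Gamma$.
The tangent lines at the smooth points of $\Gamma$ form a real surface in the
projectivized tangent bundle. This bundle has real dimension $6$, and the automorphisms
of $\PP^2$ act on it transitively. Hence, after composing $\pi$ with almost any
automorphism, the singular points of $\Gamma$ are outside $M$, and $\Gamma$ has no
tangencies with the leaves.

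Near a point of $\pi^{-1}(M)$ the map $\pi$ is then either invertible, or of the form
$(z,w)\mapsto(z^k,w)$ with the leaves of $M$ transversal to $z=0$. In the second case the
leaves are graphs $w=f(\lambda,z)$, and their preimages are the disjoint graphs
$w=f(\lambda,z^k)$. So $\pi^{-1}(M)$ is a topological Levi-flat hypersurface. It has no
compact leaf, since such a leaf would be mapped onto a compact leaf of $M$.

\end{document}
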